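\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\mm}{{\cal M}}
\newcommand{\nb}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sss}{\mathbb S}
\newcommand{\tm}{T_{max}}
\newcommand{\aaa}{|A|^2}
\newcommand{\proof}{\noindent\emph{Proof. }}
\newcommand{\cvd}{\hfill$\blacksquare$ \bigskip}

\begin{document}

\title{An optimal convergence theorem for mean curvature flow of hypersurfaces in the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the mean curvature flow of a closed hypersurface of the unit sphere $\sss^{m+1}$, $m\geq 2$, with principal curvatures in $(-1,1)$ converges to a round point or to a great sphere. The bound does not depend on the dimension and cannot be improved. It follows from a nonlocal pinching condition which we show to be invariant under the flow: at each point, the radii of the largest balls touching the hypersurface from its two sides add up to at least $\pi/2$. All Clifford hypersurfaces satisfy this condition with equality, and they are the only exceptions to convergence. We also classify the ancient solutions satisfying the condition.
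\end{abstract}

\medskip

\noindent {\bf MSC 2020 subject classification} 53E10, 53C40, 35B40 \bigskip

\section{Introduction}

Let $\mm_t$ be a closed hypersurface of dimension $m\geq 2$ moving by mean curvature in the unit sphere $\sss^{m+1}$. Throughout the paper hypersurfaces are smooth and connected. We write $\ld_1\leq\dots\leq\ld_m$ for the principal curvatures, $H$ for their sum and $\aaa$ for the sum of their squares. Positive ambient curvature allows some nonconvex hypersurfaces to become round under the flow, and we ask how much nonconvexity it can compensate. The natural obstructions are the {\em Clifford hypersurfaces}
$$
\{(x,y)\in\mathbb R^{j+1}\times\mathbb R^{m-j+1} : |x|=\cos s,\ |y|=\sin s\},
\qquad 1\leq j\leq m-1,\quad 0<s<\frac\pi2,
$$
and their images under isometries. They have two constant principal curvatures, with product $-1$.

Huisken \cite{H2} proved that the flow converges to a round point or to a great sphere if
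$$
\aaa<\frac{1}{m-1}H^2+2 \quad (m\geq 3), \qquad\qquad \aaa<\frac34H^2+\frac43\quad (m=2).
$$
Other bounds of the form $\aaa<f(H)$ with the same conclusion were found by Lei and Xu \cite{LX} and by Pu \cite{Pu}. A weaker quadratic bound gives cylindrical estimates and a flow with surgery in the sphere, see Langford and Nguyen \cite{LN}. Pipoli and Sinestrari \cite{PS}, whose paper was the starting point of this one, obtained cylindrical estimates in the complex and quaternionic projective spaces. For surfaces, Andrews \cite{A1} reached the optimal hypothesis $1+\ld_1\ld_2>0$ by replacing the mean curvature with a fully nonlinear speed.

A convergence theorem based on $\aaa$ and $H$ is limited by the Clifford hypersurfaces $\sss^1\times\sss^{m-1}$, and cannot be sharp on the other products. Here we give a condition for the mean curvature flow which is sharp on all of them. If $\mm$ is embedded and $x\in\mm$, let $r_+(x)$ and $r_-(x)$ be the radii of the largest open geodesic balls which are disjoint from $\mm$ and tangent to it at $x$, one on each side. We call
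$$
\theta(x)=r_+(x)+r_-(x)
$$
the {\em thickness} of $\mm$ at $x$. It equals $\pi$ on geodesic spheres, exceeds $\pi/2$ on convex hypersurfaces, and equals $\pi/2$ on every Clifford hypersurface.

\begin{Theorem}\label{main}
Let $m\geq 2$ and let $\mm_0\subset\sss^{m+1}$ be a closed embedded hypersurface such that
\begin{equation}\label{pinch}
\theta\geq\frac\pi2 \qquad\text{at every point.}
\end{equation}
Then \eqref{pinch} holds along the mean curvature flow of $\mm_0$ up to the maximal time $\tm$, and exactly one of the following occurs.
\begin{enumerate}
\item[(i)] $\tm<\infty$ and $\mm_t$ shrinks to a round point.
\item[(ii)] $\tm=\infty$ and $\mm_t$ converges smoothly and exponentially to a great sphere.
\item[(iii)] $\mm_0$ is a Clifford hypersurface.
\end{enumerate}
\end{Theorem}

No sign is required of the mean curvature. Although \eqref{pinch} is nonlocal, it follows from simple bounds on the principal curvatures, even for immersions.

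\begin{Corollary}\label{cor}
Let $m\geq 2$ and let $\mm_0$ be a closed immersed hypersurface of $\sss^{m+1}$ such that
\begin{equation}\label{op}
|\ld_i|<1 \qquad\text{everywhere, for } i=1,\dots,m.
\end{equation}
Then its mean curvature flow behaves as in (i) or (ii). More generally, this holds if $\mm_0$ is two-sided and
\begin{equation}\label{op2}
1+\Big(\min_{\mm_0}\ld_1\Big)\Big(\max_{\mm_0}\ld_m\Big)>0.
\end{equation}
\end{Corollary}

The Clifford hypersurfaces with $s=\pi/4$ show that \eqref{op} is optimal for every $m$, and each Clifford hypersurface gives equality in \eqref{op2}.

The class defined by \eqref{op} is large. It contains the outer parallel at distance $\pi/4$ of any closed strictly convex hypersurface, so every $m$-tuple in $(-1,1)^m$ occurs as the principal curvatures at some point of an admissible $\mm_0$. Thus, for any given value of $H$ in $(-m,m)$, the supremum of the admissible values of $\aaa$ is at least $m-1$. On the other hand, one of the products $\sss^1\times\sss^{m-1}$ has $\aaa=2\sqrt{m-1}$ and $|H|<m$. For $m\geq6$, therefore, no convergence theorem with a hypothesis $\aaa<f(H)$ can contain Corollary \ref{cor}, whatever the function $f$. We do not claim that quadratic pinching implies \eqref{pinch}.

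Our method also applies to solutions defined for all negative times.

\begin{Theorem}\label{ancient}
Let $m\geq2$ and let $\mm_t\subset\sss^{m+1}$, $t\in(-\infty,0]$, be a mean curvature flow of closed embedded hypersurfaces satisfying \eqref{pinch} for every $t$. Then $\mm_t$ is a fixed great sphere, a family of shrinking geodesic spheres, or a family of Clifford hypersurfaces.
\end{Theorem}

No bound on curvature or area is assumed. The theorem contains the classification of convex ancient mean curvature flows in the sphere, for which we refer to Bryan, Ivaki and Scheuer \cite{BIS}. Quadratically pinched ancient solutions were treated by Huisken and Sinestrari \cite{HS}.

The proofs use the ball curvatures $\cot r_+$ and $-\cot r_-$. Their study by the maximum principle is due to Andrews \cite{A2} and to Andrews, Langford and McCoy \cite{ALM}, and was carried to the sphere by Andrews, Han, Li and Wei \cite{AHLW}. Andrews and Langford \cite{AL} used them to prove roundness for convex solutions, and Brendle \cite{B} exploited the gradient term in their evolution. In those papers each ball curvature is compared with a positive speed. The new step here is to couple the two curvatures with each other: we find that $\cot\theta$ is a subsolution of the linearized flow, see \eqref{key}. The constant $\pi/2$ has a static precedent in a theorem of Ge \cite{G}, by which a closed embedded hypersurface with normal injectivity radius larger than $\pi/4$ is homeomorphic to a sphere.

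Our results concern the sphere, and do not settle the question of surgery in projective spaces raised in \cite{PS}. The preimage of a hypersurface of $\mathbb{CP}^n$ or $\mathbb{HP}^n$ under the Hopf map has $\ld_1\ld_m\leq-1$, so it never satisfies \eqref{pinch} strictly.

\section{Preliminaries}

We regard $\sss^{m+1}$ as a subset of $\mathbb R^{m+2}$. Let $F:\mm\times[0,\tm)\to\sss^{m+1}$ solve
$$
\partial_tF=-H\nu,
$$
where $\nu$ is a unit normal and $A=d\nu$ is the shape operator, with components $h_{ij}$. Embeddedness is preserved by the flow. At a fixed time we identify $x\in\mm$ with $F(x,t)$, and we call {\em inner} the side of $\mm_t$ into which $-\nu$ points.

Set $\Box=\partial_t-\Delta$. We have $\Delta F=-H\nu-mF$, $\partial_t\nu=\nb H+HF$ and $\Delta\nu=\nb H-\aaa\nu-HF$. Hence
\begin{equation}\label{evF}
\Box F=mF,\qquad \Box\nu=\aaa\nu+2HF.
\end{equation}
The curvature satisfies, see \cite{H1,H2},
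\begin{equation}\label{evA}
\Box h^i_j=(\aaa-m)h^i_j+2H\delta^i_j,\qquad \Box H=(\aaa+m)H.
\end{equation}
The solution exists as long as $|A|$ stays bounded. We also use the standard derivative estimates: if $Q\geq1$ and $|A|\leq 2Q$ on $\mm\times[t-Q^{-2},t]$, then $|\nb^lA|\leq C(l,m)Q^{l+1}$ at time $t$.

We need the following classical result. Its first part is due to do Carmo and Warner \cite{dCW}, and its second part to Huisken \cite{H1}.

\begin{Theorem}\label{convex}
A closed immersed hypersurface of $\sss^{m+1}$, $m\geq2$, with positive principal curvatures is embedded and bounds a convex body. Its mean curvature flow shrinks to a round point in finite time.
\end{Theorem}

By a theorem of Cartan, see \cite[Theorem 3.29]{CR}, a closed immersed hypersurface with constant principal curvatures taking exactly two values covers a Clifford hypersurface.

For an embedded hypersurface and $x\neq y$, define
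$$
k(x,y)=-\frac{\la\nu(x),y\ra}{1-\la x,y\ra},\qquad
a(x)=\sup_{y\neq x}k(x,y),\qquad b(x)=\inf_{y\neq x}k(x,y).
$$
As $y\to x$ in a unit direction $e$, we have $k(x,y)\to h(e,e)$. Thus $k$ extends continuously to the compact space obtained from $\mm\times\mm$ by replacing the diagonal with the unit tangent bundle, see \cite{ALM,AHLW}. It follows that $a$ and $b$ are continuous, that they depend continuously on the embedding in the $C^2$ topology, and that
\begin{equation}\label{order}
b\leq\ld_1\leq\dots\leq\ld_m\leq a.
\end{equation}
Reversing $\nu$ replaces $(a,b)$ with $(-b,-a)$. If $a=b$ at one point, the hypersurface is a geodesic sphere.

A point $y$ lies in the open ball of radius $r\in(0,\pi)$ centred at $(\cos r)x-(\sin r)\nu(x)$ exactly when $k(x,y)>\cot r$. Taking $r_+$ on the inner side, we get $a=\cot r_+$, and likewise $b=-\cot r_-$. We set
\begin{equation}\label{deftau}
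\delta=a-b,\qquad \tau=\cot\theta=-\frac{1+ab}{a-b},
\end{equation}
with $\tau=-\infty$ where $\delta=0$. Condition \eqref{pinch} is equivalent to $\tau\leq0$, and also to $1+ab\geq0$.

The next statement is a form of Blaschke's rolling theorem. It connects \eqref{op2} with \eqref{pinch}.

\begin{Proposition}\label{roll}
A closed two-sided immersed hypersurface of $\sss^{m+1}$, $m\geq2$, which satisfies \eqref{op2} is embedded and has $\theta>\pi/2$ everywhere.
\end{Proposition}

\proof Write $\ld_i=\cot\rho_i$ with $\rho_i\in(0,\pi)$. Let $\rho'$ and $\rho''$ be the least and greatest values of the $\rho_i$ over the hypersurface. Then \eqref{op2} says that $\rho''-\rho'<\pi/2$. For $s\in J=(-\rho',\pi-\rho'')$ the parallel map
$$
P_s=(\cos s)F+(\sin s)\nu
$$
is an immersion, with normal $\partial_sP_s$ and principal curvatures $\cot(\rho_i+s)$.

Let $\sigma$ belong to the nonempty interval $(-\rho',\pi/2-\rho'')$. By Theorem \ref{convex}, $P_\sigma$ embeds $\mm$ as the boundary of a convex body $K_\sigma$. This body lies in the hemisphere determined by any of its tangent great spheres. Hence, for $\sigma\leq s<\sigma+\pi/2$, the unique point of $K_\sigma$ nearest to $P_s(x)$ is $P_\sigma(x)$. So $P_s$ embeds $\mm$ as the boundary of the closed $(s-\sigma)$-neighbourhood of $K_\sigma$.

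The intervals $(\sigma,\sigma+\pi/2)$ cover $J$. Therefore all the $P_s$ with $s\in J$ are embeddings, and the regions on their inner sides are strictly nested. In particular $F=P_0$ is an embedding, and $(x,s)\mapsto P_s(x)$ is injective on $\mm\times J$.

Let $s\in J\setminus\{0\}$. A shortest geodesic from $P_s(x)$ to $F(\mm)$ meets it orthogonally, from the side containing $P_s(x)$. Thus $P_s(x)=P_{s'}(y)$ for some $y$, where $s'$ has the sign of $s$ and $|s'|\leq|s|$ is the distance to $F(\mm)$. Injectivity gives $s'=s$. Hence $r_+\geq\rho'$ and $r_-\geq\pi-\rho''$, and the assertion follows. \cvd

\section{Preservation of pinching}

In this section $\mm_t$ is any closed embedded solution. Since $a$ and $b$ need not be smooth, we work with smooth functions touching them. The next lemma is the computation of \cite{ALM,AHLW,B} in this form. We include the proof because the exact gradient terms are needed.

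\begin{Lemma}\label{barrier}
Fix $(x,t)$ and an orthonormal basis $e_1,\dots,e_m$ of principal directions at this point. Set
$$
\alpha_i=a-\ld_i\geq0,\qquad\beta_i=\ld_i-b\geq0.
$$
There are real numbers $u_i,v_i$ and smooth functions $\phi\leq a$, $\psi\geq b$ on a space-time neighbourhood of $(x,t)$ such that, at $(x,t)$,
\begin{align}
\phi&=a, & \nb_i\phi&=\alpha_iu_i, & \Box\phi&=(\aaa-m)a+2H-2\sum_i\alpha_iu_i^2,\label{phi}\\
\psi&=b, & \nb_i\psi&=\beta_iv_i, & \Box\psi&=(\aaa-m)b+2H+2\sum_i\beta_iv_i^2.\label{psi}
\end{align}
\end{Lemma}

\proof It is enough to construct $\phi$, since $\psi$ is then obtained by reversing $\nu$. Either the supremum defining $a(x)$ is attained at some $y\neq x$, or $a(x)=\ld_m(x)$.

\medskip
\noindent{\em Case 1: $a(x)=k(x,y)$ with $y\neq x$.} Put $p=\nu(x)-ax$. The function $z\mapsto a+\la p,z\ra$ is nonnegative on $\mm_t$ and vanishes at $x$ and $y$. Hence $p$ is orthogonal to $x-y$ and to $T_y\mm_t$. The reflection of $\mathbb R^{m+2}$ across $(x-y)^\perp$ exchanges $x$ and $y$ and fixes $p$. It therefore maps $T_x\mm_t=\{x,p\}^\perp$ onto $T_y\mm_t=\{y,p\}^\perp$. Set
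$$
D=1-\la x,y\ra>0,\qquad u_i=\frac{\la e_i,y\ra}{D}.
$$
The reflection sends $e_i$ to $f_i=e_i+u_i(x-y)$, and
\begin{equation}\label{products}
\la e_i,f_i\ra=1-Du_i^2,\qquad \la x,f_i\ra=Du_i,\qquad \la\nu(x),y\ra=-aD.
\end{equation}

Use normal coordinates at time $t$ about $x$ and $y$, with frames $e_i$ and $f_i$. Let $\iota$ be the map between neighbourhoods of $x$ and $y$ which is the identity in these coordinates. For $(z,s)$ near $(x,t)$ define
$$
\phi(z,s)=k(z,\iota(z),s),\qquad Y(z,s)=F(\iota(z),s),\qquad P=\nu-\phi F.
$$
Then $\phi\leq a$, with equality at $(x,t)$, and
\begin{equation}\label{identity}
\phi+\la P,Y\ra\equiv0.
\end{equation}
At $(x,t)$ we have $\nb_iY=f_i$. By \eqref{evF} we also have $\Box Y=my$ and
$$
\nb_iP=-\alpha_ie_i-(\nb_i\phi)x,\qquad
\Box P=\aaa\nu+(2H-ma-\Box\phi)x+2\nb\phi.
$$
Differentiating \eqref{identity} once gives $D\nb_i\phi=\alpha_i\la e_i,y\ra$, that is, $\nb_i\phi=\alpha_iu_i$.

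Next we apply $\Box$ to \eqref{identity}. With $S=\sum_i\alpha_iu_i^2$, formulas \eqref{products} give
\begin{align*}
\la\Box P,Y\ra&=-\aaa aD+(2H-ma-\Box\phi)(1-D)+2DS,\\
\la P,\Box Y\ra&=-ma,\\
-2\sum_i\la\nb_iP,\nb_iY\ra&=2\sum_i\alpha_i(1-Du_i^2)+2DS=2ma-2H.
\end{align*}
The sum of these three expressions and $\Box\phi$ is zero. Therefore
$$
D\left(\Box\phi-\aaa a+ma-2H+2S\right)=0,
$$
which proves \eqref{phi}.

\medskip
\noindent{\em Case 2: $a(x)=\ld_m(x)$.} Let $E$ be the eigenspace of $\ld_m$, and let $\gamma$ be the geodesic of $\mm_t$ starting at $x$ with unit velocity $e\in E$. With $p$ as above, the function $a+\la p,\gamma(\cdot)\ra$ is nonnegative. Since $\gamma''=-h(\gamma',\gamma')\nu-\gamma$, it vanishes at the origin together with its first two derivatives, and its third derivative there is $-\nb_eh(e,e)$. This must also vanish. By the Codazzi equations and polarization, $\nb h=0$ on $E\times E\times E$. We can therefore write
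$$
\nb_ih_{mm}=\alpha_iu_i,\qquad\text{with } u_i=0 \text{ whenever } \alpha_i=0.
$$

Choose a time-independent vector field $V$ near $x$ such that, at $(x,t)$,
$$
V=e_m,\qquad \nb_mV=\sum_iu_ie_i,\qquad \nb_iV=0\quad(i<m).
$$
Let $\phi=h(V,V)/g(V,V)$, where $g$ is the induced metric. Then $\phi\leq\ld_m\leq a$, with equality at $(x,t)$. Since $V$ is an eigenvector there, $\nb_i\phi=\nb_ih_{mm}=\alpha_iu_i$ and $\partial_t\phi=\partial_th^m_m$. The Laplacian of the identity $(h-\phi g)(V,V)=0$ gives
$$
\Delta\phi=\Delta h_{mm}+4\sum_iu_i\nb_mh_{im}-2\sum_i\alpha_iu_i^2
=\Delta h_{mm}+2\sum_i\alpha_iu_i^2,
$$
where we used the Codazzi equations again. Now \eqref{phi} follows from \eqref{evA}. \cvd

We now combine the two ball curvatures.

\begin{Proposition}\label{sub}
Suppose that $\delta(x,t)>0$. There are smooth functions $\hat\tau\leq\tau$ and $\hat\delta\leq\delta$ near $(x,t)$, with equality at $(x,t)$, which satisfy at this point
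\begin{align}
\Box\hat\tau&\leq(\aaa+m)\tau-\frac2\delta\sum_i(a-\ld_i)(\ld_i-b),\label{key}\\
\Box\hat\delta&\leq(\aaa-m)\delta.\label{gap}
\end{align}
\end{Proposition}

\proof Take $\phi,\psi$ from Lemma \ref{barrier}. Near $(x,t)$ we have $b\leq\psi<\phi\leq a$. The function $\hat\delta=\phi-\psi$ satisfies \eqref{gap}, as one sees by subtracting \eqref{psi} from \eqref{phi}.

Consider $\Phi(a,b)=-(1+ab)/(a-b)$ on $\{a>b\}$. Its derivatives are
$$
\Phi_a=\frac{1+b^2}{\delta^2}>0,\qquad \Phi_b=-\frac{1+a^2}{\delta^2}<0,
$$
$$
\Phi_{aa}=-\frac{2(1+b^2)}{\delta^3},\qquad
\Phi_{ab}=\frac{2(1+ab)}{\delta^3},\qquad
\Phi_{bb}=-\frac{2(1+a^2)}{\delta^3}.
$$
By the signs of $\Phi_a$ and $\Phi_b$, the function $\hat\tau=\Phi(\phi,\psi)$ touches $\tau$ from below. We compute $\Box\hat\tau$ by the chain rule.

Since $\sum_i\alpha_i\beta_i=-\aaa+(a+b)H-mab$, the terms without $u_i,v_i$ are
\begin{align*}
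(\aaa-m)(a\Phi_a+b\Phi_b)+2H(\Phi_a+\Phi_b)
&=\frac{(\aaa-m)(1-ab)-2H(a+b)}{\delta}\\
&=(\aaa+m)\tau-\frac2\delta\sum_i\alpha_i\beta_i.
\end{align*}
Since $\alpha_i+\beta_i=\delta$, the terms containing $u_i,v_i$ are, for each $i$,
\begin{align*}
&-2\Phi_a\alpha_iu_i^2+2\Phi_b\beta_iv_i^2
-\Phi_{aa}\alpha_i^2u_i^2-2\Phi_{ab}\alpha_i\beta_iu_iv_i-\Phi_{bb}\beta_i^2v_i^2\\
&\qquad=-\frac{2\alpha_i\beta_i}{\delta^3}\left[(1+b^2)u_i^2+2(1+ab)u_iv_i+(1+a^2)v_i^2\right]\\
&\qquad=-\frac{2\alpha_i\beta_i}{\delta^3}\left[(u_i+v_i)^2+(bu_i+av_i)^2\right]\leq0.
\end{align*}
This proves \eqref{key}. \cvd

The coefficients of $\tau$ and $\delta$ in \eqref{key} and \eqref{gap} differ by the constant $2m$. This makes the pinching improve exponentially.

\begin{Theorem}\label{estimate}
Let $\ep\geq0$. If $\ep(a-b)^2\leq1+ab$ on $\mm_0$, then
\begin{equation}\label{est}
\ep\, e^{2mt}(a-b)^2\leq1+ab
\end{equation}
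on $\mm_t$ for all $t\in[0,\tm)$. In particular, \eqref{pinch} is preserved.
\end{Theorem}

\proof Inequality \eqref{est} says that $G=\tau+\ep e^{2mt}\delta$ is nonpositive. The function $G$ is continuous with values in $[-\infty,\infty)$. Fix $T<\tm$ and a constant $K>\aaa+m$ on $\mm\times[0,T]$.

Suppose that $e^{-Kt}G$ has a positive maximum on $\mm\times[0,T]$. At a maximum point we have $t>0$ and $\delta>0$. The smooth function $e^{-Kt}(\hat\tau+\ep e^{2mt}\hat\delta)$ also has a local maximum there, relative to $\mm\times[0,T]$. By \eqref{order}, \eqref{key} and \eqref{gap},
$$
0\leq\Box\left(e^{-Kt}(\hat\tau+\ep e^{2mt}\hat\delta)\right)\leq(\aaa+m-K)e^{-Kt}G<0,
$$
a contradiction. \cvd

\begin{Proposition}\label{rigid}
Suppose that $\mm_0$ satisfies \eqref{pinch} and that $\theta(x_0,t_0)=\pi/2$ for some $x_0$ and some $t_0>0$. Then $\mm_t$ is a Clifford hypersurface for all $t\in[0,\tm)$.
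\end{Proposition}

\proof We know that $\tau\leq0$. At each point the continuous function $w=\max\{\tau,-1\}$ is touched from below by a smooth function $\hat w$ with $\Box\hat w\leq0$ at that point: take $\hat\tau$ or the constant $-1$. Hence $w$ is a viscosity subsolution of the heat equation. The strong maximum principle, see \cite{DL}, gives $\tau\equiv0$ on $\mm\times[0,t_0]$. Equivalently, $ab\equiv-1$ there.

At any point of $\mm\times(0,t_0)$ the function $\hat\tau$ now has a local maximum, so $\Box\hat\tau\geq0$. By \eqref{key}, every $\ld_i$ equals $a$ or $b$. Since $a>b$, the multiplicities of these values are locally constant, and hence constant. Neither is zero, for otherwise $\mm_t$ would be umbilical, hence a geodesic sphere, and then $a=b$.

Being eigenvalues of constant multiplicity, $a$ and $b$ are smooth. Their gradients therefore agree with those of the touching functions in Lemma \ref{barrier}. Thus $\nb_ia=0$ when $\ld_i=a$, and $\nb_ib=0$ when $\ld_i=b$. Since $ab=-1$, both gradients vanish. By continuity $\mm_0$ also has exactly two principal curvatures, both constant, so it is a Clifford hypersurface. The same holds at later times, because the flow preserves the symmetries of $\mm_0$. \cvd

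\section{Convergence}

We first show that a single point of large curvature forces the whole hypersurface to be convex.

\begin{Lemma}\label{large}
Let $0<\ep\leq1$ and $L=\sqrt{2/\ep}$. Suppose that a closed embedded hypersurface satisfies $\ep(a-b)^2\leq1+ab$ everywhere, and that $\max\{|a|,|b|\}\geq8L/\ep$ at some point. Then all its principal curvatures are positive for one choice of $\nu$.
\end{Lemma}

\proof We claim that, at any point where $\max\{|a|,|b|\}\geq L$, the numbers $a,b$ have the same sign and
$$
\min\{|a|,|b|\}>\frac\ep8\max\{|a|,|b|\}.
$$
To see this we may assume $a\geq|b|$. If $b\leq\ep a/8$, then
$$
1\geq\ep(a-b)^2-ab\geq\Big(\frac{49}{64}-\frac18\Big)\ep a^2>\frac{\ep L^2}{2}=1,
$$
which is impossible.

By the claim, we can choose $\nu$ so that $b(x_0)\geq L$ at some point $x_0$. The inner region is disjoint from the outer tangent ball at $x_0$, so it lies in a closed ball of radius $\operatorname{arccot}b(x_0)$. No inner tangent ball can have a larger radius. Hence $a\geq b(x_0)\geq L$ everywhere. The claim now gives $\ld_1\geq b>0$ everywhere. \cvd

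\noindent{\em Proof of Theorem \ref{main}.} Preservation of \eqref{pinch} is part of Theorem \ref{estimate}. The three cases exclude each other, since a Clifford hypersurface is not diffeomorphic to a sphere.

Suppose that $\mm_0$ is not a Clifford hypersurface. By Proposition \ref{rigid}, $1+ab>0$ at all positive times. After a shift in time we may assume that \eqref{est} holds for some $\ep\in(0,1]$. If $\max\{|a|,|b|\}$ ever reaches $8L/\ep$, then Lemma \ref{large} and Theorem \ref{convex} give (i).

Otherwise $a$ and $b$ are uniformly bounded. By \eqref{order} so is $|A|$. Thus $\tm=\infty$, and all derivatives of $A$ are bounded for $t\geq1$. By \eqref{order} and \eqref{est}, the trace-free part $A^\circ$ of $A$ satisfies
$$
|A^\circ|\leq\sqrt m\,(a-b)\leq Ce^{-mt}.
$$
For any tensor $T$ on a closed manifold, the one-dimensional interpolation inequality along geodesics gives
$$
\sup|\nb T|^2\leq C\sup|T|\,\sup|\nb^2T|,
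$$
with $C$ depending only on the dimension. By induction, every derivative of $A^\circ$ decays exponentially. The Codazzi equations give $\nb H=\frac m{m-1}\operatorname{div}A^\circ$, so $|\Delta H|\leq Ce^{-ct}$ for some $c>0$ and all $t\geq1$.

Fix a point of $\mm$. Wherever $H\neq0$, equation \eqref{evA} gives
$$
\partial_t\Big(|H|-\frac Cme^{-ct}\Big)\geq m\Big(|H|-\frac Cme^{-ct}\Big).
$$
If the quantity in parentheses were ever positive, it would grow without bound. Hence $|H|\leq\frac Cme^{-ct}$. So $A$ and all its derivatives decay exponentially. Integrating the flow equation, we find that $F(\cdot,t)$ converges exponentially in every $C^l$ norm to a totally geodesic immersion. This is a covering of a great sphere, and it is a diffeomorphism because $m\geq2$. This is case (ii). \cvd

\noindent{\em Proof of Corollary \ref{cor}.} Under \eqref{op2}, Proposition \ref{roll} shows that $\mm_0$ is embedded with $\theta>\pi/2$. So Theorem \ref{main} applies, and (iii) is excluded. For two-sided immersions \eqref{op} implies \eqref{op2}. A one-sided immersion cannot satisfy \eqref{op}, since Proposition \ref{roll} would make its connected two-sided double cover an embedding. \cvd

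\section{Ancient solutions}

Throughout this section $\mm_t$, $t\leq0$, is as in Theorem \ref{ancient}, and $\mu_t$ is its area measure. We want to apply Theorem \ref{estimate} from very negative times. For this we need bounds on area and curvature.

By \eqref{pinch}, one of $r_+(x),r_-(x)$ is at least $\pi/4$. Thus for each $x\in\mm_t$ we can choose $n(x)\in\{\nu(x),-\nu(x)\}$ such that
\begin{equation}\label{ball}
\la n(x),y\ra\leq1-\la x,y\ra=\tfrac12|x-y|^2\qquad\text{for all } y\in\mm_t.
\end{equation}

\begin{Lemma}\label{area}
The area of $\mm_t$ is bounded by a constant depending only on $m$. Consequently
\begin{equation}\label{energy}
\int_{-\infty}^0\int_{\mm_t}H^2\,d\mu_t\,dt<\infty.
\end{equation}
\end{Lemma}

\proof Cover the compact space of orthonormal pairs $(x,n)$ in $\mathbb R^{m+2}$ by finitely many sets
$$
U_l=\{(x,n): |x-x_l|<1/10,\ |n-n_l|<1/10\},
$$
with $(x_l,n_l)$ orthonormal. Suppose that $x,y\in\mm_t$ and that $(x,n(x))$ and $(y,n(y))$ belong to $U_l$. Applying \eqref{ball} at both points, and using $\la x+y,x-y\ra=0$, we get
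$$
|\la n_l,x-y\ra|\leq\tfrac15|x-y|,\qquad |\la x_l,x-y\ra|\leq\tfrac1{10}|x-y|.
$$
On the set of such points, the projection onto the $m$-dimensional space $\{x_l,n_l\}^\perp$ therefore has a $2$-Lipschitz inverse. This bounds the area. Then \eqref{energy} follows from $\frac d{dt}|\mm_t|=-\int H^2d\mu_t$. \cvd

\begin{Lemma}\label{curv}
The curvature $|A|$ is bounded on $\mm\times(-\infty,0]$.
\end{Lemma}

\proof Suppose that $\max|A|(\cdot,T_j)\to\infty$ for some $T_j\to-\infty$. Let $(x_j,t_j)$ maximize $(t-T_j+1)\aaa$ on $\mm\times[T_j-1,T_j]$, and set $Q_j=|A|(x_j,t_j)$. Then $Q_j\to\infty$, and $|A|\leq2Q_j$ on $\mm\times[t_j-Q_j^{-2},t_j]$ for large $j$. Hence $|\nb A|\leq CQ_j^2$ at time $t_j$.

Follow the geodesic of $\mm_{t_j}$ from $x_j$ in a principal direction with $|\ld_i|$ largest. Along it $|\nu'(0)|\geq Q_j/\sqrt m$ and $|\nu''|\leq CQ_j^2$. Stopping at a small fixed multiple of $Q_j^{-1}$, we find $y_j\in\mm_{t_j}$ and $c>0$ with
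$$
|x_j-y_j|\to0,\qquad c\leq|\nu(x_j)-\nu(y_j)|\leq1.
$$
Pass to a subsequence such that $x_j,y_j\to x$, $n(x_j)\to n_1$, $n(y_j)\to n_2$, and $\mu_{t_j}$ converges weakly to a measure $\mu$. The unit vectors $n_1,n_2\in T_x\sss^{m+1}$ are linearly independent. By \eqref{ball}, the functions
$$
f_l(z)=\la x+n_l,z\ra-1,\qquad l=1,2,
$$
are nonpositive on the support of $\mu$.

For any smooth function $\zeta$ on the sphere,
$$
\Big|\frac d{dt}\int\zeta\,d\mu_t\Big|\leq C(\zeta)\int(|H|+H^2)\,d\mu_t.
$$
By Lemma \ref{area} it follows that $\mu_{t_j+s_j}\to\mu$ for every bounded sequence $s_j$. By \eqref{energy} we can choose $s_j\in[-1,0]$ with $\int H^2d\mu_{t_j+s_j}\to0$. Passing to a varifold limit, we see that $\mu$ is the weight of a stationary $m$-varifold in $\sss^{m+1}$.

Next we check that $x$ lies in the support of $\mu$. In $\mathbb R^{m+2}$, the velocity of $\mm_t$ differs from its mean curvature vector by the normal vector $mF$, of length $m$. Huisken's monotonicity formula with this forcing term gives $\frac d{dt}\int\varrho\,d\mu_t\leq\frac{m^2}4\int\varrho\,d\mu_t$ for the $m$-dimensional backward heat kernel $\varrho$. Centring $\varrho$ at $(x_j,t_j)$ and letting $j\to\infty$, we obtain
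$$
\int(4\pi s)^{-m/2}e^{-|z-x|^2/(4s)}\,d\mu(z)\geq e^{-m^2s/4}\qquad\text{for all } s>0.
$$
Letting $s\to0$ shows that $x$ is in the support.

For $\Lambda>0$ consider the function
$$
q(z)=f_1(z)+f_2(z)+\Lambda\big(f_1(z)^2+f_2(z)^2\big)-(1-\la x,z\ra)
$$
on the sphere. Its Hessian at $x$ is $-3\bar g+2\Lambda(n_1\otimes n_1+n_2\otimes n_2)$, where $\bar g$ is the round metric. The trace of this form on any $m$-plane of $T_x\sss^{m+1}$ is at least
$$
-3m+2\Lambda(1-|\la n_1,n_2\ra|).
$$
Fix $\Lambda$ so that this is positive. Choose a small ball $U$ about $x$ on which all such traces remain positive and $|f_l|\leq1/\Lambda$. On the support of $\mu$ in $\overline U$ we have $q\leq-(1-\la x,z\ra)$, while $q(x)=0$.

Let $\chi\geq0$ be smooth and nondecreasing, with $\chi(0)>0$ and $\chi=0$ on $(-\infty,-\eta]$. For small $\eta>0$, the field $\chi(q)\bar\nb q$ vanishes near the part of the support lying on $\partial U$. It can therefore be cut off in $U$ without being changed near the support. Its divergence on every $m$-plane is nonnegative, and it is positive near $x$. This contradicts stationarity. \cvd

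\noindent{\em Proof of Theorem \ref{ancient}.} If $\theta=\pi/2$ at some point and time, Proposition \ref{rigid}, applied from arbitrarily early times, shows that all the $\mm_t$ are Clifford hypersurfaces. So assume that $\theta>\pi/2$ everywhere. By Theorem \ref{main}, $\mm$ is diffeomorphic to $\sss^m$.

By \eqref{energy} there are times $t_j\to-\infty$ with $\int H^2d\mu_{t_j}\to0$. Lemmas \ref{area} and \ref{curv} and the derivative estimates bound the area, the curvature and all its derivatives. By the compactness theorem for immersions, see \cite{Br}, a subsequence of $F(\cdot,t_j)$ converges smoothly, after reparametrization, to a minimal immersion $F_\infty:\mm\to\sss^{m+1}$.

From \eqref{order} and $1+ab>0$ we get $1+\ld_i\ld_l>0$ on every $\mm_t$. Hence $1+\ld_i\ld_l\geq0$ for $F_\infty$. Simons' identity for a minimal hypersurface reads
$$
\tfrac12\Delta\aaa=|\nb A|^2+\sum_{i<l}(\ld_i-\ld_l)^2(1+\ld_i\ld_l).
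$$
Integrating it, we find that $\nb A=0$ and that any two distinct principal curvatures of $F_\infty$ have product $-1$. So they take at most two values. They cannot take two, because $\sss^m$ does not cover a Clifford hypersurface. Thus $F_\infty$ is totally geodesic, and it is a diffeomorphism onto a great sphere.

It follows that $a$ and $b$ tend to zero uniformly on $\mm_{t_j}$. In particular $(a-b)^2\leq1+ab$ on $\mm_{t_j}$ for large $j$. Theorem \ref{estimate} gives, at any fixed time $t$,
$$
(a-b)^2\leq e^{-2m(t-t_j)}(1+ab)
$$
for all large $j$. Letting $j\to\infty$ we obtain $a=b$. So every $\mm_t$ is a geodesic sphere, and the solution is either a fixed great sphere or a shrinking one. \cvd

\end{document}
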